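# Contrast-independent computation of eigenpairs in two dimensions by Dirichlet pinning

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomized method for computing the first $k$ eigenpairs of any discrete Schrödinger operator on a planar graph, or on a graph excluding a fixed minor. For $N$ unknowns and accuracy $\varepsilon$ it takes $(Nk+k^\omega)\operatorname{polylog}(N/\varepsilon)$ operations, where $\omega$ is an exponent of matrix multiplication. The edge weights and the potential are arbitrary, and no spectral gap is required. The method rests on an approximate converse to Cauchy interlacing: Dirichlet conditions at $k\operatorname{polylog}(N/\varepsilon)$ vertices raise the ground state energy to within $\varepsilon$ of the $(k+1)$-st eigenvalue. These vertices can be found greedily, because some column of the Green's function is always close to a ground state in Rayleigh quotient. As applications, we obtain near-linear algorithms for Fiedler vectors of weighted planar graphs and for two-dimensional diffusion and Anderson problems of arbitrary contrast. In contrast, on a grid with just two layers, the second eigenvalue is as hard to compute as the least eigenvalue of a dense matrix with a comparable number of entries.

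## 1 Introduction

For linear systems arising from scalar diffusion problems, robustness with respect to the coefficients is well understood. Every symmetric diagonally dominant system can be solved in near-linear time, whatever the size and arrangement of its entries [23]. No comparable result has been available for the eigenvalue problem, although high contrast media and disordered potentials are among its main applications.

Preconditioned iterations such as LOBPCG [13] converge at rates that depend on relative spectral gaps. Multilevel correction [15] and numerical upscaling [17] instead use a coarse space that captures the bottom of the spectrum. Xie, Zhang and Owhadi [25] combined multilevel correction with gamblets [19] and obtained near-linear complexity for rough coefficients; a related hierarchical method is given in [12]. The constants in [25] depend on the ellipticity of the operator, and the coarse space has to be fine enough to resolve the eigenvalue gap. The experiments in [25] go further. They include a coefficient of contrast $10^6$ and an Anderson model, both in two dimensions. They raise the question of whether near-linear complexity holds uniformly in the coefficients, the potential and the gaps.

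A better linear solver does not answer this question. Weakly coupled inclusions or wells can put a constant fraction of the spectrum in a tiny interval next to the eigenvalue of interest. A shift that resolves this interval makes the system indefinite. Ahmadinejad, Jambulapati, Saberi and Sidford [2] treated the ground state, where the shifted matrix is still an M-matrix. For the second eigenvalue of a graph Laplacian, the near-linear algorithm of [23] has a cost polynomial in $1/\varepsilon$. To our knowledge, the best general route to high accuracy on planar graphs has been to factor shifted matrices by nested dissection [16, 4], at a cost of $N^{3/2}$, or $N^{\omega/2}$, per shift.

The purpose of this paper is to answer the question in two dimensions. Let $A$ be a symmetric $N\times N$ matrix with $\|A\|\le1$, with nonpositive off-diagonal entries, and whose graph excludes a fixed minor. We prove the following.

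1. There is a set $S$ of $O(k\log^{10}N\,\log(1/\varepsilon))$ indices such that deleting the corresponding rows and columns leaves a matrix with least eigenvalue at least $\lambda_{k+1}(A)-\varepsilon$ (Theorem 3.2).
2. The first $k$ eigenpairs of $A$ can be computed to accuracy $\varepsilon$ in $(Nk+k^\omega)\operatorname{polylog}(N/\varepsilon)$ operations (Theorem 3.5). Up to logarithms this is the size of the output when $k\le N^{1/(\omega-1)}$.
3. A near-linear algorithm for $k=2$ on a grid with two layers would give a near-quadratic algorithm for the least eigenvalue of every dense symmetric matrix (Theorem 4.3).

The set $S$ takes the place of the coarse space. Once it is pinned, every linear system that we need reduces to a positive definite M-matrix system.

The main new ingredient is a Green's function estimate, Theorem 2.4. Its proof starts from the flow duality and the crossing argument that Biswal, Lee and Rao [6] used to bound Laplacian eigenvalues of minor-free graphs; see [14] for the most recent bounds of that type. Those bounds involve the maximum degree, and they lose their force when the weights are arbitrary. We use the crossings to construct a vertex of small resistance instead. The greedy rule for choosing pins is the nuclear score studied by Fornace and Lindsey [11], whose guarantees concern the trace norm. The final reduction to $S$ combines fixed-interface substructuring [10] with resolvent quadrature [20].

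**Outline.** Section 2 describes the setting, proves the Green's function estimate and recalls the linear solver. Section 3 presents the pinning method and its analysis. Section 4 gives the applications and the reduction for two layers.

**Notation.** Eigenvalues $\lambda_1\le\lambda_2\le\cdots$ are repeated according to multiplicity, and $\|\cdot\|$ is the Euclidean or spectral norm. The letter $C$ denotes an absolute constant that may vary between occurrences. We count operations on real numbers. We fix $\omega\in(2,3]$ such that $n\times n$ matrices can be multiplied in $O(n^\omega)$ operations; $\omega=2.372$ is admissible [3]. The symbol $\widetilde O$ hides a polynomial in the parameter $h$ defined below, in $\log N$, and in the logarithms of the reciprocal tolerances. "With high probability" means that the failure probability can be made smaller than any fixed power of $1/N$ and of the tolerances.

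## 2 Green's Function Estimates and the Linear Solver

### 2.1 The setting

Let $V=\{1,\dots,N\}$ with $N\ge3$. We call a real symmetric matrix $A$ a *Schrödinger matrix* if $A_{uv}\le0$ for $u\ne v$. Its diagonal is unrestricted. Its graph has an edge $uv$ whenever $A_{uv}<0$.

We assume throughout that **this graph has no $K_h$ minor**, where $h\ge3$. Planar graphs satisfy the assumption with $h=5$, and graphs on a fixed surface satisfy it with a constant $h$. Such a graph has $O(Nh\sqrt{\log h})$ edges [24]. The assumption is preserved by shifts, by positive diagonal scalings and by passing to principal submatrices.

**Example 2.1.** On a polygon in $\mathbb R^2$, with Dirichlet or Neumann conditions, consider
$$-\operatorname{div}(a\nabla u)+Wu=\lambda\, m\,u,$$
where $a>0$, $m>0$ and $W$ are bounded measurable scalar functions. Use piecewise linear elements on a triangulation without obtuse angles, and lump the two zero order terms. If $B$ is the diagonal mass matrix and $A_0$ is the matrix of the left-hand side, then $A=B^{-1/2}A_0B^{-1/2}$ is a Schrödinger matrix with a planar graph. Five-point schemes also give such matrices.

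**Example 2.2.** The Laplacian and the normalized Laplacian of a weighted $K_h$-minor-free graph are Schrödinger matrices, and remain so after any potential is added.

### 2.2 A vertex of small resistance

Consider a connected $K_h$-minor-free graph on at most $N$ vertices, with conductances $c_e>0$ and a positive probability measure $\mu$ on its vertices. Write $\mu(g)$ for the mean of $g$, and
$$\mathcal D(g)=\sum_{e=uv}c_e|g(u)-g(v)|^2 .$$
Assume the Poincaré inequality
$$\operatorname{Var}_\mu(g)\le t\,\mathcal D(g)\qquad\text{for all }g. \tag{2.1}$$

A *routing* is a probability law $w$ on oriented simple paths, one-vertex paths included, under which the first and last vertices are independent with law $\mu$. We set
$$\theta(e)=w\{\pi: e\in\pi\},\qquad \mathcal E(w)=\sum_e\frac{\theta(e)^2}{c_e}.$$
The next two lemmas adapt arguments of [6].

**Lemma 2.1.** *There is a routing with $\mathcal E(w)\le Ct\log^2N$.*

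*Proof.* Routings form a compact convex set. Let $w$ minimize $\mathcal E$, put $\mathcal E=\mathcal E(w)$ and $\ell_e=\theta(e)/c_e$, and let $d$ be the shortest path pseudometric with edge lengths $\ell_e$. Optimality gives $\sum_e\ell_e\theta'(e)\ge\sum_e\ell_e\theta(e)=\mathcal E$ for every other routing. Routing along shortest paths, we obtain
$$\mathcal E\le\mathbb E\,d(X,Y),$$
where $X,Y$ are independent with law $\mu$.

By Bourgain's theorem [7], there is a map $\Phi$ into Euclidean space with
$$|\Phi(x)-\Phi(y)|\le d(x,y)\le C\log N\,|\Phi(x)-\Phi(y)|.$$
Thus $\mathcal D(\Phi)\le\sum_ec_e\ell_e^2=\mathcal E$. Applying (2.1) to each coordinate of $\Phi$ gives
$$\mathcal E^2\le C\log^2N\;\mathbb E|\Phi(X)-\Phi(Y)|^2\le Ct\log^2N\;\mathcal E.\qquad\square$$

**Lemma 2.2.** *Two independent paths drawn from any routing share a vertex with probability at least $\alpha:=1/(2h^4)$.*

*Proof.* Form an auxiliary graph by replacing each edge $ij$ of $K_h$ with a path $i,y_{ij},y_{ji},j$. Map its vertices independently into the network with law $\mu$. Orient its edges, and for each of them independently draw a path from $w$ conditioned on the assigned endpoints. Two auxiliary edges with no common vertex receive independent samples of $w$. There are at most $9h^4/8$ such pairs of edges.

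Suppose that every such pair receives disjoint paths. Let $T_i$ be the union of the paths assigned to the edges at $i$. The sets $T_i$ are connected and pairwise disjoint. The path assigned to $y_{ij}y_{ji}$ joins $T_i$ to $T_j$. It avoids all other $T_l$ and all other middle paths, and it contains a subpath from $T_i$ to $T_j$ whose interior avoids both sets. This produces a $K_h$ minor, which is impossible.

So some pair always intersects, and the union bound shows that the intersection probability is at least $8/(9h^4)$. $\square$

**Theorem 2.3.** *Under (2.1), there is a vertex $v$ such that*
$$|g(v)-\mu(g)|^2\le Ch^8t\log^4N\;\mathcal D(g)\qquad\text{for all }g. \tag{2.2}$$

*Proof.* Take the routing of Lemma 2.1. We construct a random walk that starts at a crossing of two paths and repeatedly changes path, doubling its range each time.

*Step 1: a core of paths.* For a family $\mathcal P$ of paths, let $q(\pi)$ be the total weight of the paths in $\mathcal P$ that meet $\pi$, and let $M=\sum_{\pi\in\mathcal P}w(\pi)q(\pi)$. Begin with the support of $w$, for which $M\ge\alpha$ by Lemma 2.2. As long as some $\pi\in\mathcal P$ has $q(\pi)<\alpha/4$, delete it. Each deletion lowers $M$ by at most $w(\pi)\alpha/2$. The final family therefore satisfies
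$$M\ge\alpha/2,\qquad q(\pi)\ge\alpha/4\quad\text{for all }\pi\in\mathcal P .$$
Let $\mathcal Q$ be the symmetric probability law that gives mass $w(\pi)w(\pi')/M$ to each ordered intersecting pair in $\mathcal P$. For such a pair, let $Z(\pi,\pi')=Z(\pi',\pi)$ be the common vertex of least index.

*Step 2: a move at scale $r\le\alpha/4$.* For each $\pi\in\mathcal P$, divide $[0,q(\pi))$ into consecutive intervals, one of length $w(\pi')$ for each $\pi'\in\mathcal P$ meeting $\pi$. Arrange them in the order in which the vertices $Z(\pi,\pi')$ occur along $\pi$. Separately, divide $[0,q(\pi))$ into equal *blocks* with length in $[r,2r)$.

Given a pair $(\pi',\pi)$, choose $x$ uniformly in the interval of $\pi'$. Then choose $x'$ uniformly in the block containing $x$, and let $\pi''$ be the path whose interval contains $x'$. The move replaces $(\pi',\pi)$ with $(\pi,\pi'')$. It *traverses* the part of $\pi$ between $Z(\pi,\pi')$ and $Z(\pi,\pi'')$. It has three properties.

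(a) Conditionally on the past, $\pi''$ equals any given path $\pi^*$ with probability at most $w(\pi^*)/r$.

(b) If $(\pi',\pi)$ has law $\mathcal Q$, then so does $(\pi,\pi'')$. Indeed, both $(\pi,x)$ and $(\pi,x')$ have law $w(\pi)\,dx/M$.

(c) If $(\pi',\pi)$ has law $\mathcal Q$, then an edge $e$ is traversed with probability at most $4r\theta(e)/\alpha$. Indeed, for $e\in\pi$ there is a point of $[0,q(\pi)]$ that separates the intervals whose vertex precedes $e$ from those whose vertex follows it. Traversing $e$ requires $x$ and $x'$ to lie on opposite sides of this point, which confines $x$ to one block. The probability is thus at most $\sum_{\pi\ni e}2r\,w(\pi)/M$.

*Step 3: the walk.* Put $J=\lceil\log_2N\rceil$ and $r_j=2^{j-J}\alpha/4$ for $0\le j\le J$. Draw $(\pi_0,\pi_1)$ from $\mathcal Q$, and set $Z_0=Z(\pi_0,\pi_1)$. For $j=1,\dots,J$, obtain $(\pi_j,\pi_{j+1})$ from $(\pi_{j-1},\pi_j)$ by a move at scale $r_j$. Let $\Gamma_j\subset\pi_j$ be the subpath traversed. Finally, let $\Gamma_{J+1}$ be the part of $\pi_{J+1}$ between $Z(\pi_J,\pi_{J+1})$ and its first vertex $X$. The paths $\Gamma_1,\dots,\Gamma_{J+1}$ form a walk from $Z_0$ to $X$.

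Call $v$ *heavy* if $\mathbb P(Z_0=v)\ge1/(2N)$. Then $Z_0$ is heavy with probability at least $1/2$. For heavy $v$ and every path $\pi$,
$$\mathbb P(\pi_j=\pi\mid Z_0=v)\le \frac{w(\pi)}{r_{j-1}},\qquad 1\le j\le J+1. \tag{2.3}$$
For $j\ge2$ this follows from (a). For $j=1$, the left-hand side is at most $2Nw(\pi)/M\le4Nw(\pi)/\alpha\le w(\pi)/r_0$.

Define
$$\theta_j^v(e)=\mathbb P(e\in\Gamma_j\mid Z_0=v),\qquad \mathcal E_j^v=\sum_e\frac{\theta_j^v(e)^2}{c_e}.$$
By (2.3), $\theta^v_j(e)\le\theta(e)/r_{j-1}$ for heavy $v$. Together with (b) and (c), this gives, for $j\le J$,
$$\sum_{v\text{ heavy}}\mathbb P(Z_0=v)\,\theta_j^v(e)^2\le\frac{\theta(e)}{r_{j-1}}\cdot\frac{4r_j\theta(e)}{\alpha}=\frac{8\,\theta(e)^2}{\alpha}.$$
Hence there is a heavy vertex $v$ for which
$$\sum_{j=1}^J\mathcal E_j^v\le\frac{16J\mathcal E}{\alpha},\qquad\mathcal E_{J+1}^v\le\frac{16\,\mathcal E}{\alpha^2}.$$

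*Step 4: conclusion.* Let $\nu$ be the law of $X$ given $Z_0=v$. Summing the increments of $g$ along the walk and applying Cauchy–Schwarz, we find
$$|g(v)-\nu(g)|\le\mathcal D(g)^{1/2}\sum_{j=1}^{J+1}(\mathcal E_j^v)^{1/2}\le4\Big(\frac J{\sqrt\alpha}+\frac1\alpha\Big)\big(\mathcal E\,\mathcal D(g)\big)^{1/2}.$$
By (2.3), $\nu\le(4/\alpha)\mu$. Therefore
$$|\nu(g)-\mu(g)|^2\le\frac4\alpha\operatorname{Var}_\mu(g)\le\frac{4t}{\alpha}\mathcal D(g).$$
These two bounds and Lemma 2.1 imply (2.2). $\square$

**Remark 2.1.** Consider the Markov chain with jump rates $c_{uv}/\mu(u)$. The best constant in (2.1) is its relaxation time, and the best constant in (2.2) is the mean hitting time of $v$ from stationarity. So every reversible chain on a minor-free graph has a state that is hit within a polylogarithmic multiple of the relaxation time.

### 2.3 Columns of the Green's function

Let $K$ be a positive definite Schrödinger matrix and $G=K^{-1}$. The *score* of a vertex is
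$$\rho_v(G)=\frac{\|Ge_v\|^2}{G_{vv}} .$$
This is the reciprocal of the Rayleigh quotient of $K$ at the column $Ge_v$. In particular, $\rho_v(G)\le\|G\|$.

**Theorem 2.4.** *There is an integer $\kappa=\lceil Ch^8\log^5N\rceil$ such that every positive definite Schrödinger matrix $K$ of order at most $N$, with a $K_h$-minor-free graph, satisfies*
$$\max_v\rho_v(K^{-1})\ge\frac{\|K^{-1}\|}{\kappa}. \tag{2.4}$$

*Proof.* Restricting to a component on which $\|G\|$ is attained, we may assume that the graph is connected. The ground state of $K$ need not have a spectral gap, so we replace it with a nonlinear ground state, which does.

Put $p=2+1/\log N$ and
$$\Lambda=\min\{f^TKf:\ \|f\|_p=1\}.$$
Since $\|f\|^2\le N^{1-2/p}\|f\|_p^2\le2\|f\|_p^2$, we have $\Lambda\le2/\|G\|$. Passing from $f$ to $|f|$ does not increase $f^TKf$, so there is a nonnegative minimizer $f$. It satisfies
$$Kf=\Lambda f^{p-1},$$
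where powers and products of vectors are taken entrywise. If $f_v=0$, this equation forces $f$ to vanish at all neighbors of $v$. Hence $f>0$.

Define $\mu(v)=f_v^p$ and $c_{uv}=-K_{uv}f_uf_v$. Expanding the quadratic form gives the ground state identity
$$(fg)^TK(fg)=\mathcal D(g)+\Lambda\,\mu(g^2)\qquad\text{for all }g. \tag{2.5}$$
Suppose $\mu(g)=0$. As $s\to0$, the vector $f_s=f(1+sg)$ satisfies
$$f_s^TKf_s=\Lambda+s^2\big(\mathcal D(g)+\Lambda\mu(g^2)\big),\qquad\|f_s\|_p^2=1+(p-1)s^2\mu(g^2)+O(s^3).$$
Minimality yields $\mathcal D(g)\ge(p-2)\Lambda\mu(g^2)$. Thus (2.1) holds with $t=(\log N)/\Lambda$.

Let $v$ be the vertex given by Theorem 2.3, and let $R=Ch^8\log^5N/\Lambda$ be the constant in (2.2). For every $g$,
$$|g(v)|\le\sqrt{R\,\mathcal D(g)}+\sqrt{\mu(g^2)}\le\sqrt{R+\Lambda^{-1}}\,\sqrt{\mathcal D(g)+\Lambda\mu(g^2)}.$$
Choose $g$ so that $fg=Ge_v$. By (2.5), this gives
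$$G_{vv}\le f_v^2\,(R+\Lambda^{-1}).$$
On the other hand, Hölder's inequality gives
$$f_v=(Ge_v)^TKf=\Lambda\,(Ge_v)^Tf^{p-1}\le\Lambda\|Ge_v\|_p\le\Lambda\|Ge_v\|.$$
Combining the last two estimates, we obtain
$$\rho_v(G)\ge\frac1{\Lambda(1+\Lambda R)}\ge\frac{\|G\|}{2(1+Ch^8\log^5N)}.\qquad\square$$

**Remark 2.2.** Let $K$ be the Laplacian of the discrete $d$-dimensional torus of side $n$, plus $n^{-2}I$. Fourier series show that $\|G\|/\rho_v(G)$ has order $\log n$ for $d=2$ and order $n$ for $d=3$. So a logarithm is necessary in (2.4), and the estimate fails in three dimensions even for constant coefficients.

### 2.4 The linear solver

We use the theorem of Spielman and Teng [23]: a symmetric diagonally dominant system of order $N$ with $n_z$ nonzero entries can be solved to relative energy error $\zeta$ in expected time $O(n_z\log^CN\log(1/\zeta))$. Restarting long runs turns this into a bound that holds with high probability.

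The extension to M-matrices is due to [2]. We include a short proof of the form that we need.

**Lemma 2.5.** *Let $H$ be a Schrödinger matrix as in Section 2.1, of order at most $N$ and with $\|H\|\le2$, and let $\eta,\zeta\in(0,1)$. Each of the following takes $\widetilde O(N)$ operations, with high probability.*

(i) *Finding $\sigma\in[\lambda_1(H)-2\eta,\ \lambda_1(H)-\eta]$.*

(ii) *Given $\sigma\le\lambda_1(H)-\eta$, computing a factorization $H-\sigma=D^TD$ with $\widetilde O(N)$ nonzero entries, and computing $(H-\sigma)^{-1}b$ with error at most $\zeta\|b\|$.*

*Proof.* If $K=H-\sigma$ is positive definite, then $K^{-1}$ has nonnegative entries. Call $x$ a *scaling* for $K$ if $\|Kx-\mathbf 1\|_\infty\le1/2$. In that case $1/(2K_{vv})\le x_v\le2\sqrt N/\lambda_1(K)$. With $X=\operatorname{diag}(x)$,
$$XKX=\sum_{uv}|K_{uv}|x_ux_v(e_u-e_v)(e_u-e_v)^T+\sum_vx_v(Kx)_v\,e_ve_v^T,$$
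where the first sum is over the edges. This matrix is diagonally dominant. A scaling thus provides both the factorization and a solver. For $\sigma\le-4$, the condition number of $K$ is at most $3$, and Richardson iteration gives a scaling.

Suppose that we have a solver for $K$. Since $K$ has a nonnegative ground state,
$$\|K^{-1}\|^j\le\|K^{-j}\mathbf 1\|\le\sqrt N\|K^{-1}\|^j.$$
So $O(\log N)$ solves give a number $\delta\in[\lambda_1(K)/4,\lambda_1(K)/2]$. For $0\le\delta'\le\delta$, the series $\sum_{j\ge0}(\delta')^jK^{-j-1}\mathbf 1$ converges with ratio at most $1/2$, and it gives a scaling for $K-\delta'$. Advancing the shift by $\delta$ multiplies $\lambda_1(K)$ by a factor in $[1/2,3/4]$.

For (ii), advance from $-4$ until the target is reached. For (i), stop at the first shift $\sigma'$ with $\delta\le\eta/4$, and return $\sigma'-\eta$. There are $O(\log(2/\eta))$ advances. All condition numbers are polynomial in $N/\eta$, so inverse polynomial tolerances suffice in the inner solves. $\square$

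Scores can be estimated by random projection, as in [22, 11].

**Lemma 2.6.** *In the situation of Lemma 2.5(ii), let $|\sigma|\le3$ and $G=(H-\sigma)^{-1}$. A vertex with at least half the maximal score can be found in $\widetilde O(N)$ operations, with high probability.*

*Proof.* We have $\rho_v(G)=\|Ge_v\|^2/\|DGe_v\|^2$. Let $\Omega_1,\Omega_2$ be normalized random sign matrices with logarithmically many rows. By the Johnson–Lindenstrauss lemma [1], the squared column norms of $\Omega_1G$ and $\Omega_2DG$ approximate all the numerators and denominators within a factor $1\pm0.1$. Each row of these two matrices costs one solve. Since $\|Ge_v\|\ge G_{vv}\ge1/5$, inverse polynomial solver errors are negligible. Choose the vertex with the largest estimated ratio. $\square$

## 3 Pinning Method for the Eigenvalue Problem

For $S\subset V$, write $F=V\setminus S$ and define
$$E(S)=\lambda_1(A_{FF}),\qquad E(V)=+\infty .$$
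This is the ground state energy with Dirichlet conditions on $S$, and it is nondecreasing in $S$. For $\sigma<E(S)$, let $G_S$ be $(A_{FF}-\sigma)^{-1}$, extended by zero to an $N\times N$ matrix. The block inverse formula shows that, for $v\in F$,
$$G_{S\cup\{v\}}=G_S-yy^T,\qquad y=\frac{G_Se_v}{\sqrt{(G_S)_{vv}}},\qquad\|y\|^2=\rho_v(G_S). \tag{3.1}$$
In Sections 3.1 and 3.2 we assume $\|A\|\le2$ and $1\le k<N$, and we write $\lambda_j=\lambda_j(A)$.

### 3.1 One Pinning Step

**Algorithm 1 (One pinning step).** The input is a set $S$ and a number $\Delta\in(0,4]$. The algorithm stops at once if $S$ ever equals $V$.

1. Put $\delta=\Delta/(12\kappa)$, and compute $\sigma\in[E(S)-2\delta,\,E(S)-\delta]$.
2. Keeping $\sigma$ fixed, repeat the following $12\kappa k$ times: add to $S$ a vertex $v\notin S$ whose score $\rho_v(G_S)$ is at least half the maximum.

**Theorem 3.1.** *If the input satisfies $E(S)\ge\lambda_{k+1}-\Delta$, then the output $S'$ satisfies*
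$$E(S')\ge\lambda_{k+1}-\Big(1-\frac1{12\kappa}\Big)\Delta .$$

*Proof.* Suppose that $E(S')<\lambda_{k+1}-\Delta+\delta$. Then $S'\ne V$. The hypothesis and the choice of $\sigma$ give
$$\sigma+\delta\le E(S')<E(S)+\delta\le\sigma+3\delta,\qquad\lambda_{k+1}-\sigma>\Delta. \tag{3.2}$$

Let $\Pi$ be the orthogonal projector onto $k$ leading eigenvectors of the initial matrix $G_S$. By Cauchy interlacing and (3.2),
$$\|(I-\Pi)G_S(I-\Pi)\|\le\frac1{\lambda_{k+1}-\sigma}<\frac1\Delta .$$
We follow the quantity $\operatorname{tr}(\Pi G_T)$ as $T$ grows from $S$ to $S'$. It is always nonnegative, and its initial value is at most $k/\delta=12\kappa k/\Delta$.

At every stage, (3.2) gives $\|G_T\|>1/(3\delta)$. By Theorem 2.4, the vector $y$ in (3.1) for the chosen vertex satisfies
$$\|y\|^2>\frac1{6\kappa\delta}=\frac2\Delta .$$
Since $yy^T\preceq G_T\preceq G_S$, we also have $\|(I-\Pi)y\|^2<1/\Delta$. So each new pin lowers $\operatorname{tr}(\Pi G_T)$ by $\|\Pi y\|^2>1/\Delta$. After $12\kappa k$ pins the trace is negative, a contradiction. $\square$

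### 3.2 Multilevel Pinning

**Algorithm 2 (Multilevel pinning).** The input is a tolerance $\eta\in(0,1)$.

1. Set $S=\emptyset$ and $\Delta=4$.
2. While $\Delta>\eta$, apply Algorithm 1 and then multiply $\Delta$ by $1-1/(12\kappa)$.

**Theorem 3.2.** *With high probability, Algorithm 2 takes $\widetilde O(Nk)$ operations and returns a set $S$ with*
$$|S|\le C\kappa^2k\log(4/\eta),\qquad\lambda_1(A_{FF})\ge\lambda_{k+1}(A)-\eta. \tag{3.3}$$

*Proof.* Initially $E(\emptyset)=\lambda_1\ge\lambda_{k+1}-4$. By Theorem 3.1, the inequality $E(S)\ge\lambda_{k+1}-\Delta$ is maintained. There are at most $\lceil12\kappa\log(4/\eta)\rceil$ levels, and each adds at most $12\kappa k$ pins. Within a level we always have $E(S)-\sigma\ge\delta\ge\eta/(12\kappa)$. By Lemmas 2.5 and 2.6, each shift and each pin therefore costs $\widetilde O(N)$ operations. $\square$

**Remark 3.1.** Interlacing gives $\lambda_1(A_{FF})\le\lambda_{|S|+1}(A)$ for every $S\ne V$. So at least $k$ pins are needed whenever $\lambda_k<\lambda_{k+1}-\eta$, and (3.3) is optimal up to logarithmic factors. The algorithm uses no information about the spectrum.

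A first consequence is a solver for indefinite systems of Helmholtz type.

**Corollary 3.3.** *Suppose that $A$ has at most $k$ negative eigenvalues and no eigenvalue in $(-\eta,\eta)$. After $\widetilde O(Nk+k^\omega)$ operations of preprocessing, each system $Ax=b$ can be solved with error at most $\zeta\|b\|$ in $\widetilde O(N+k^2)$ operations, with high probability.*

*Proof.* Apply Algorithm 2 with tolerance $\eta/2$, so that $A_{FF}\succeq\eta/2$. Form $\Sigma=A_{SS}-A_{SF}A_{FF}^{-1}A_{FS}$ by $|S|$ solves, and invert it in $O(|S|^\omega)$ operations [8]. Block elimination then requires two solves with $A_{FF}$ and one product with $\Sigma^{-1}$. Since $\|\Sigma^{-1}\|=\|(A^{-1})_{SS}\|\le1/\eta$, errors are amplified by at most a power of $1/\eta$. $\square$

### 3.3 Computation of the Eigenpairs

We use two further results from the literature.

*Dense diagonalization* [21, Corollary 2.4]. Let $M$ be a real symmetric $s\times s$ matrix with $\|M\|=O(1)$. In $O(s^\omega\log s+s^2\operatorname{polylog}(s/\zeta))$ operations one can compute a diagonal matrix $D$, and a matrix within $\zeta$ of an orthogonal matrix $O$, such that $\|M-ODO^T\|\le\zeta$.

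*Minami's estimate* [18, 9]. Let $\Xi$ be diagonal, with independent entries whose densities are bounded by $b$. For every symmetric $N\times N$ matrix $A$ and every interval $I$, the probability that $A+\Xi$ has at least two eigenvalues in $I$ is at most $C(bN|I|)^2$.

The second result lets us separate the eigenvalues by a small random perturbation, in the spirit of [5]. The resulting gaps are only inverse polynomial, but our costs depend on their logarithms.

We first show that the part of the spectrum below $E(S)$ can be read from small matrices indexed by $S$.

**Lemma 3.4.** *Let $\|A\|\le2$, $\emptyset\ne S\ne V$ and $s=|S|$. Let $\beta,\gamma,\zeta\in(0,1)$, and suppose that*
$$|\tau|\le3,\qquad\tau\le E(S)-\gamma/8,\qquad\operatorname{dist}(\tau,\operatorname{spec}A)\ge\beta .$$
*Let the columns of $U$ be orthonormal eigenvectors for the eigenvalues below $\tau$, let $\Lambda$ be the diagonal matrix of these eigenvalues, and let $U_S$ consist of the rows of $U$ indexed by $S$. Then:*

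(i) *$\|U_Sc\|\ge(\gamma/80)\|c\|$ for all $c$.*

(ii) *The matrices $P=U_SU_S^T$ and $Q=U_S\Lambda U_S^T$ can be computed with error $O(\zeta)$ in $\widetilde O(Ns+s^\omega)$ operations, with high probability.*

*Proof.* (i) Let $x=Uc$ be a unit vector, and put $r=\|x_S\|$. Then
$$0\ge x^T(A-\tau)x\ge\frac\gamma8(1-r^2)-4r-5r^2\ge\frac\gamma8-10r .$$

(ii) Put $y_j=e^{j\vartheta}$. There are $\vartheta$ and $J$, with $1/\vartheta$ and $J\vartheta$ of order $\log(2/(\beta\zeta))$, such that
$$\Big|\operatorname{sign}x-\frac{2\vartheta}\pi\sum_{|j|\le J}y_j\operatorname{Re}\frac1{x-\mathrm iy_j}\Big|\le\zeta\qquad\text{for }\beta\le|x|\le5. \tag{3.4}$$
Indeed, the sum over all integers $j$ equals
$$\operatorname{sign}(x)\,\frac\vartheta\pi\sum_j\operatorname{sech}(j\vartheta-\log|x|).$$
By Poisson summation this differs from $\operatorname{sign}x$ by $O(e^{-\pi^2/\vartheta})$. The omitted tails are $O(e^{-J\vartheta}/\beta)$.

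Now $UU^T=\frac12(I-\operatorname{sign}(A-\tau))$ and $A(A-z)^{-1}=I+z(A-z)^{-1}$. So (3.4) expresses $P$ and $Q$, with error $O(\zeta)$, in terms of $A_{SS}$ and the matrices $((A-z_j)^{-1})_{SS}$, where $z_j=\tau+\mathrm iy_j$. The coefficients are polynomial in $1/(\beta\zeta)$. Moreover,
$$\big((A-z)^{-1}\big)_{SS}=\Sigma(z)^{-1},\qquad\Sigma(z)=A_{SS}-z-A_{SF}(A_{FF}-z)^{-1}A_{FS}.$$

To apply $(A_{FF}-z_j)^{-1}$, put $K=A_{FF}-\tau\succeq\gamma/8$ and $y=y_j$, and iterate
$$x\leftarrow x+\frac{1+\mathrm i}2\,(K+y)^{-1}\big(b-(K-\mathrm iy)x\big).$$
The iteration matrix is normal. For an eigenvalue $\lambda$ of $K$, its corresponding eigenvalue is $\frac12\big(1-\mathrm i\frac{\lambda-y}{\lambda+y}\big)$, which has modulus at most $1/\sqrt2$. Logarithmically many real solves from Lemma 2.5 thus suffice.

Each $\Sigma(z_j)$ can therefore be formed in $\widetilde O(Ns)$ operations and inverted in $O(s^\omega)$ operations [8]. Since $\|\Sigma(z_j)^{-1}\|\le1/\beta$, it is enough to run the solves with a tolerance polynomial in $\beta\gamma\zeta/N$. $\square$

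**Algorithm 3 (Eigenpairs).** The input is $A$ with $\|A\|\le1$, an integer $k$, and $\varepsilon\in(0,1/2)$. Put $\gamma=c\,\varepsilon^2/N^3$ and $\zeta=(\varepsilon/N)^{C_0}$, where $c$ is a small and $C_0$ a large absolute constant. If $k=N$, or if Step 2 returns $S=V$, use dense diagonalization instead.

1. Set $\widehat A=A+\Xi$, where $\Xi$ is diagonal with independent entries uniform in $[0,\varepsilon/2]$. From here on, $E$, $U$, $\Lambda$, $P$ and $Q$ refer to $\widehat A$.
2. Apply Algorithm 2 to $\widehat A$ with $\eta=\gamma/4$ to obtain $S$.
3. Compute $\sigma\in[E(S)-\gamma/4,\,E(S)-\gamma/8]$, and draw $\tau$ uniformly from $[\sigma-\gamma/4,\sigma]$.
4. Compute symmetric approximations $\widetilde P,\widetilde Q$ by Lemma 3.4, with $\beta=\gamma/(32N)$.
5. Diagonalize $\widetilde P$. Let $D_1$ and $O_1$ contain the eigenvalues above $\frac12(\gamma/80)^2$ and their eigenvectors. Put $Y=O_1D_1^{-1/2}$.
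6. Diagonalize $Y^T\widetilde QY$, and let $(\widetilde\lambda_i,c_i)$, $1\le i\le k$, be its first $k$ eigenpairs.
7. Return the values $\widetilde\lambda_i$ and the vectors $\widetilde u_i$ given by
$$(\widetilde u_i)_S=\widetilde PYc_i,\qquad(\widetilde u_i)_F=-(\widehat A_{FF}-\widetilde\lambda_i)^{-1}\widehat A_{FS}(\widetilde u_i)_S .$$

Steps 5–7 are carried out with tolerance $\zeta$.

**Theorem 3.5.** *Let $A$ be an $N\times N$ Schrödinger matrix with $\|A\|\le1$ whose graph has no $K_h$ minor. Let $1\le k\le N$ and $0<\varepsilon<1/2$. With probability at least $1-1/N$, Algorithm 3 takes*
$$(Nk+k^\omega)\,\big(h\log(N/\varepsilon)\big)^{O(1)}$$
*operations and returns $\widetilde\Lambda=\operatorname{diag}(\widetilde\lambda_1,\dots,\widetilde\lambda_k)$ and $\widetilde U=[\widetilde u_1,\dots,\widetilde u_k]$ such that*
$$\max_{i\le k}|\widetilde\lambda_i-\lambda_i(A)|\le\varepsilon,\qquad\|A\widetilde U-\widetilde U\widetilde\Lambda\|\le\varepsilon,\qquad\|\widetilde U^T\widetilde U-I\|\le\varepsilon. \tag{3.5}$$

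*Proof.* In the two dense cases we have $N=\widetilde O(k)$, and the claim follows from [21]. Otherwise, let $(\widehat\lambda_i,\widehat u_i)$ be the eigenpairs of $\widehat A$.

Cover $[-2,2]$ with $O(1/\gamma)$ intervals of length $2\gamma$, so that any two points at distance less than $\gamma$ lie in a common interval. By Minami's estimate, all gaps of $\widehat A$ are at least $\gamma$, except with probability $CN^2\gamma/\varepsilon^2\le1/(4N)$. Theorem 3.2 then gives
$$E(S)\ge\widehat\lambda_k+\tfrac34\gamma,\qquad\widehat\lambda_k+\tfrac14\gamma\le\tau\le E(S)-\tfrac18\gamma. \tag{3.6}$$
At most one eigenvalue lies within $\beta$ of the interval from which $\tau$ is drawn. So $\operatorname{dist}(\tau,\operatorname{spec}\widehat A)\ge\beta$, except with probability $8\beta/\gamma=1/(4N)$. We allow a further probability $1/(2N)$ for the failure of any subroutine. Outside these events, Lemma 3.4 applies, and the number $r$ of eigenvalues below $\tau$ satisfies $k\le r\le|S|$.

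Write $O_*(\zeta)$ for a quantity of norm at most $\zeta(N/\varepsilon)^C$, with $C$ independent of $C_0$. By Lemma 3.4(i), the matrix $P$ has $r$ eigenvalues of size at least $(\gamma/80)^2$, and its other eigenvalues vanish. By Weyl's inequality, Step 5 retains exactly $r$ columns, and
$$\|Y\|\le C/\gamma,\qquad Y^TPY=I+O_*(\zeta).$$
The square matrix $U_S^TY$ therefore equals $T+O_*(\zeta)$ for some orthogonal matrix $T$. Consequently,
$$Y^T\widetilde QY=T^T\Lambda T+O_*(\zeta).$$
The entries of $\Lambda$ are $\gamma$-separated. So the Weyl and Davis–Kahan inequalities give, after a choice of signs,
$$\widetilde\lambda_i=\widehat\lambda_i+O_*(\zeta),\qquad Tc_i=e_i+O_*(\zeta).$$
It follows that
$$(\widetilde u_i)_S=U_S(U_S^TY)c_i+O_*(\zeta)=(\widehat u_i)_S+O_*(\zeta).$$

The exact eigenvector satisfies $(\widehat u_i)_F=-(\widehat A_{FF}-\widehat\lambda_i)^{-1}\widehat A_{FS}(\widehat u_i)_S$. By (3.6), $\widehat A_{FF}-\widetilde\lambda_i\succeq\gamma/2$ for $i\le k$. Hence Lemma 2.5 applies in Step 7, and $\widetilde u_i=\widehat u_i+O_*(\zeta)$. The vectors $\widehat u_i$ are orthonormal and $\|\widehat A-A\|\le\varepsilon/2$. This proves (3.5) when $C_0$ is large enough.

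It remains to count operations. Step 2 costs $\widetilde O(Nk)$ and gives $|S|=\widetilde O(k)$. Step 3 costs $\widetilde O(N)$, and Step 4 costs $\widetilde O(Nk+k^\omega)$. Steps 5 and 6, together with the products $\widetilde PYc_i$, cost $\widetilde O(k^\omega)$. The rest of Step 7 consists of $k$ solves. $\square$

**Remark 3.2.** The theorem counts arithmetic operations and accounts for the errors of all inexact solves. We have not carried out a rounding error analysis or optimized the logarithmic factors, and we make no claim about practical running times.

## 4 Applications and Limits

### 4.1 High contrast diffusion and Anderson localization

**Corollary 4.1.** *In Example 2.1, suppose that $a\le a_1$, $|W|\le W_1$ and $m\ge m_0>0$. Let $\ell$ be the least altitude of a triangle, and put $\Lambda_*=1+(a_1\ell^{-2}+W_1)/m_0$. Given the assembled matrices, the first $k$ discrete eigenpairs can be computed to absolute accuracy $\varepsilon$, in the sense of (3.5), in*
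$$(Nk+k^\omega)\operatorname{polylog}(N\Lambda_*/\varepsilon)$$
*operations, with probability at least $1-1/N$.*

*Proof.* Comparing element matrices gives $\|A\|\le C\Lambda_*$. Apply Theorem 3.5 to $A/(C\Lambda_*)$ with tolerance $\varepsilon/(C\Lambda_*)$. $\square$

No lower bound on $a$ is needed, and nothing is assumed about the geometry of the inclusions or wells. Similarly, taking $k=2$ in Example 2.2 gives the algebraic connectivity and a Fiedler vector, in the sense of (3.5), of any weighted planar graph in $N\operatorname{polylog}(N/\varepsilon)$ operations.

**Remark 4.1.** The experiments in [25] use bilinear elements on squares, with $a$ constant on each square. The nine-point graph contains large clique minors. Nevertheless, with lumped zero order terms, all the results of Section 3 remain valid for this discretization.

To see this, note that the excluded minor is used only to ensure sparsity and to apply Theorem 2.3 to the conductances in (2.5). A square with coefficient $a$ contributes $a\phi_u\phi_v/6$ to each side $uv$ and $a\phi_u\phi_v/3$ to each diagonal $uv$. Here $\phi=B^{-1/2}f$, extended by zero to the vertices that are absent. Number the corners cyclically so that $\phi_1$ is largest. Then
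$$\phi_2\phi_4(g_2-g_4)^2\le2\phi_1\phi_2(g_1-g_2)^2+2\phi_1\phi_4(g_1-g_4)^2 .$$
Deleting the diagonal $24$ from each square leaves a planar network whose form satisfies $\mathcal D'\le\mathcal D\le5\mathcal D'$. Theorem 2.3 applied to $\mathcal D'$ gives (2.2) for $\mathcal D$, with the constant multiplied by $5$.

### 4.2 Two layers

We finally show what an extension to three dimensions would imply. The first step realizes an arbitrary symmetric matrix inside a dense Laplacian.

**Lemma 4.2.** *Let $M$ be a symmetric $n\times n$ matrix with $\|M\|\le1$. In $O(n^2)$ operations one can construct weights $w_{ij}\in[1,3]$ on the complete graph with $2n$ vertices whose Laplacian $L_0$ satisfies $\lambda_2(L_0)=4n-1+\lambda_1(M)$.*

*Proof.* Put $M'=M-I$, whose spectrum lies in $[-2,0]$, and set
$$L_0=\frac12\begin{pmatrix}M'&-M'\\-M'&M'\end{pmatrix}+4nI-2\,\mathbf 1\mathbf 1^T .$$
The row sums vanish, and the off-diagonal entries lie in $[-3,-1]$. On vectors $(x,-x)$ the eigenvalues are $4n+\lambda_j(M')\in(0,4n]$. On vectors $(x,x)$ they are $0$, once, and otherwise $4n$. $\square$

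**Theorem 4.3.** *Given $M$ as in Lemma 4.2 and $\varepsilon\in(0,1/2)$, one can construct in $O(n^2)$ operations positive conductances on the $2n\times2n\times2$ grid, with contrast $(n/\varepsilon)^{O(1)}$, whose Laplacian $L$ satisfies*
$$\big|4n\lambda_2(L)-(4n-1)-\lambda_1(M)\big|\le\varepsilon .$$
*Consequently, suppose that $\lambda_2(L)$ can be computed on all such grids to accuracy $\varepsilon\|L\|$ in $N^a\operatorname{polylog}(N/\varepsilon)$ operations, with $a\ge1$. Then the least eigenvalue of every symmetric $n\times n$ matrix of norm at most $1$ can be computed to accuracy $\varepsilon$ in $n^{2a}\operatorname{polylog}(n/\varepsilon)$ operations.*

*Proof.* Put $m=2n$ and $\Theta=152m^3/\varepsilon$. Define *wire* $i$ to consist of row $i$ of the lower layer, column $i$ of the upper layer, and the vertical edge joining them at $(i,i)$. The wires are trees with $2m$ vertices each, and they partition the vertices of the grid.

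Give the edges of the wires conductance $\Theta$. For $i\ne j$, the vertical edge at $(i,j)$ joins wires $i$ and $j$; give it conductance $w_{ij}/2$. Give all remaining edges conductance $1/\Theta$. Accordingly,
$$L=\Theta L_w+R+R',\qquad0\preceq R\preceq3I,\qquad\|R'\|\le4/\Theta .$$

The kernel $\mathcal K$ of $L_w$ consists of the vectors that are constant on each wire. The compression of $R$ to $\mathcal K$ is unitarily equivalent to $L_0/(2m)$. On $\mathcal K^\perp$ we have $\Theta L_w\succeq\Gamma:=\Theta/(2m)^2$, by the Poincaré inequality on a tree. For $x=y+z$ with $y\in\mathcal K$ and $z\in\mathcal K^\perp$,
$$x^T(\Theta L_w+R)x\ge y^TRy-6\|y\|\|z\|+\Gamma\|z\|^2\ge y^TRy-\frac{18}\Gamma\|y\|^2+\frac\Gamma2\|z\|^2 .$$
Since $\lambda_2(L_0)/(2m)\le1\le\Gamma/2$, the min-max principle gives
$$\Big|\lambda_2(L)-\frac{\lambda_2(L_0)}{2m}\Big|\le\frac{18}\Gamma+\frac4\Theta\le\frac\varepsilon{2m}.$$
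The first claim now follows from Lemma 4.2. The second follows because $N=8n^2$ and $\|L\|\le(n/\varepsilon)^{O(1)}$. $\square$

**Remark 4.2.** Theorem 4.3 is a reduction, not an unconditional lower bound. The fastest algorithms that we know for the least eigenvalue of a dense matrix at this accuracy take matrix multiplication time [5, 21]. Any exponent $a<\omega/2$ for two layers would improve on them, whereas Theorem 3.5 gives $a=1$ for one layer.

## References

[1] D. Achlioptas. Database-friendly random projections: Johnson–Lindenstrauss with binary coins. *J. Comput. System Sci.* 66, 2003.

[2] A. Ahmadinejad, A. Jambulapati, A. Saberi and A. Sidford. Perron–Frobenius theory in nearly linear time: positive eigenvectors, M-matrices, graph kernels, and other applications. *SODA*, 2019. arXiv:1810.02348.

[3] J. Alman, R. Duan, V. Vassilevska Williams, Y. Xu, Z. Xu and R. Zhou. More asymmetry yields faster matrix multiplication. *SODA*, 2025.

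[4] N. Alon and R. Yuster. Matrix sparsification and nested dissection over arbitrary fields. *J. ACM* 60, 2013.

[5] J. Banks, J. Garza-Vargas, A. Kulkarni and N. Srivastava. Pseudospectral shattering, the sign function, and diagonalization in nearly matrix multiplication time. *Found. Comput. Math.* 23, 2023.

[6] P. Biswal, J. R. Lee and S. Rao. Eigenvalue bounds, spectral partitioning, and metrical deformations via flows. *J. ACM* 57, 2010.

[7] J. Bourgain. On Lipschitz embedding of finite metric spaces in Hilbert space. *Israel J. Math.* 52, 1985.

[8] J. R. Bunch and J. E. Hopcroft. Triangular factorization and inversion by fast matrix multiplication. *Math. Comp.* 28, 1974.

[9] J.-M. Combes, F. Germinet and A. Klein. Generalized eigenvalue-counting estimates for the Anderson model. *J. Stat. Phys.* 135, 2009.

[10] R. R. Craig and M. C. C. Bampton. Coupling of substructures for dynamic analyses. *AIAA J.* 6, 1968.

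[11] M. Fornace and M. Lindsey. Column and row subset selection using nuclear scores: algorithms and theory for Nyström approximation, CUR decomposition, and graph Laplacian reduction. arXiv:2407.01698, 2024.

[12] T. Y. Hou, D. Huang, K. C. Lam and Z. Zhang. A fast hierarchically preconditioned eigensolver based on multiresolution matrix decomposition. arXiv:1804.03415, 2018.

[13] A. Knyazev. Toward the optimal preconditioned eigensolver: locally optimal block preconditioned conjugate gradient method. *SIAM J. Sci. Comput.* 23, 2001.

[14] B. Kolbe and J. Spalding-Jamieson. On eigenvalue bounds for bounded genus graphs and minor-free graphs. arXiv:2608.27179, 2026.

[15] Q. Lin and H. Xie. A multi-level correction scheme for eigenvalue problems. *Math. Comp.* 84, 2015.

[16] R. J. Lipton, D. J. Rose and R. E. Tarjan. Generalized nested dissection. *SIAM J. Numer. Anal.* 16, 1979.

[17] A. Målqvist and D. Peterseim. Computation of eigenvalues by numerical upscaling. *Numer. Math.* 130, 2015.

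[18] N. Minami. Local fluctuation of the spectrum of a multidimensional Anderson tight binding model. *Comm. Math. Phys.* 177, 1996.

[19] H. Owhadi. Multigrid with rough coefficients and multiresolution operator decomposition from hierarchical information games. *SIAM Rev.* 59, 2017.

[20] T. Sakurai and H. Sugiura. A projection method for generalized eigenvalue problems using numerical integration. *J. Comput. Appl. Math.* 159, 2003.

[21] A. Sobczyk. Deterministic complexity analysis of Hermitian eigenproblems. arXiv:2410.21550.

[22] D. A. Spielman and N. Srivastava. Graph sparsification by effective resistances. *SIAM J. Comput.* 40, 2011.

[23] D. A. Spielman and S.-H. Teng. Nearly linear time algorithms for preconditioning and solving symmetric, diagonally dominant linear systems. *SIAM J. Matrix Anal. Appl.* 35, 2014.

[24] A. Thomason. An extremal function for contractions of graphs. *Math. Proc. Cambridge Philos. Soc.* 95, 1984.

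[25] H. Xie, L. Zhang and H. Owhadi. Fast eigenpairs computation with operator adapted wavelets and hierarchical subspace correction. arXiv:1806.00565, 2018.
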